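\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\A{\mathbb{A}}\def\F{\mathbb{F}}\def\p{\mathfrak{p}}\def\cl{\mathfrak{c}}
\def\mc#1{\mathcal{#1}}\def\ol#1{\overline{#1}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fix}{Fix}\DeclareMathOperator{\Nm}{Nm}
\def\mot{\mathrm{mot}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}{\large\sc Algebraic modular forms and Weil numbers}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Satake parameters of the automorphic representations of any connected reductive group that is compact at infinity are pure: the squares of their values are Weil numbers. This includes the groups of type $F_4$ and $E_8$, which have no Shimura varieties. In two situations we also remove the square. The proof uses the recently established Hodge conjecture for CM abelian varieties and Milne's rationality conjecture.
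\end{abstract}

\tableofcontents

\section{Introduction}

The conjectures relating automorphic forms to motives predict that the Hecke eigenvalues of algebraic automorphic forms are made of Weil numbers. The simplest setting for this prediction is that of Gross's algebraic modular forms \cite{Gro99}. One takes a connected reductive group $G$ over a totally real field $F$ for which $G(F\otimes\R)$ is compact, and an automorphic representation $\pi$ of $G$. At a place $\p$ where $G$ and $\pi$ are unramified, $\pi_\p$ is described by its Satake parameter, an unramified character $\chi$ of a maximal torus $T(F_\p)$. If $G$ splits at $\p$, the values of $\chi$ are the eigenvalues of the corresponding element of the dual group in its algebraic representations. One expects each $\chi(t)$ to be a Weil $q$-number, where $q$ is the order of the residue field. This purity statement contains the consequence $|\chi(t)|\in q^{\Z/2}$ of Arthur's conjectures \cite{Art89}, \cite{Clo07}, and says in addition that all Galois conjugates of $\chi(t)$ have the same absolute value. Unlike temperedness, it should hold for every $\pi$.

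The known cases come from the cohomology of Shimura varieties. They include the definite quaternion algebras \cite{Bla06}, and the forms on classical groups that can be transferred to self-dual or conjugate self-dual representations of $\mathrm{GL}_n$ \cite{HT01}, \cite{Clo13}. There are results for symplectic similitude groups in the presence of a Steinberg component \cite{KS23}, and $G_2$ can be approached through an exceptional theta correspondence \cite{GS98}. No form of $F_4$ or $E_8$ has a Shimura variety of positive dimension, and we know of no earlier general purity result for these groups. The difficulty is special to number fields, since over a function field every group has moduli spaces of shtukas \cite{Laf18}.

In this paper we prove purity, up to a square, for all $G$ and all $\pi$ (Theorem \ref{thm:main}):
\begin{quote}\it
If $G$ is unramified at $\p$ and $\pi_\p$ embeds into the principal series of an unramified character $\chi$, then $\chi(t)^2$ is a Weil $q$-number for every $t\in T(F_\p)$.
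\end{quote}
There is no condition on the type of $G$, the weight, the level or the residual characteristic, and $\pi$ may be endoscopic or non-tempered. In particular $|\chi(t)|$ lies in the discrete set $q^{\Z/4}$, and a Satake parameter that is tempered under one complex embedding is tempered under all of them. We do not prove in general that the weight of $\chi(t)^2$ is even, as Arthur's conjectures require. We do prove it, so that $\chi(t)$ itself is a Weil $q$-number, in two cases. The first is when $\pi_\p$ is spherical, $q$ is not a square and $\chi^2$ is regular (Theorem \ref{thm:odd}). The second is when $G$ is adjoint and absolutely simple and $\pi$ has a Steinberg component away from $\p$ (Theorem \ref{thm:st}). We do not determine which $\pi_\p$ are tempered.

The proof expresses traces of Hecke operators as point counts over finite fields. The points are abelian motives over $\ol\F_p$ with $G$-structure. To work with them we rely on two recent preprints \cite{OAI26a}, \cite{OAI26b}, which prove the Hodge conjecture for CM abelian varieties and Milne's rationality conjecture; see \cite{Mil26} for a report. Everything we take from them is contained in Theorem \ref{thm:mot}.

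The main point is that these motives form an algebraic variety, although there is no Shimura variety to reduce. If the local degree $[F_\p:\Q_p]$ is large, the motives have small slopes. We show that their tensor powers are then cut out of the first cohomology of abelian schemes, so that the tensors defining $G$ become homomorphisms of abelian schemes. The idea of using many compact real places to perform tensor constructions on abelian varieties in characteristic $p$ is due to B\"ultel \cite{Bul05}, \cite{Bul08}, who applied it to monodromy groups and to integral models of Shimura varieties. The Hodge theory behind it is that of van Geemen's half twists \cite{vG01}. We need a version that is compatible with algebraic cycles, and we give a direct proof of it. Our varieties are analogues of the Igusa varieties of \cite{HT01} and \cite{Shi09}, and describing their points by gerbes follows Langlands and Rapoport \cite{LR87}.

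A large local degree is obtained by cyclic base change. We therefore have to make two comparisons of fixed points: one between torsors and motives, and one between $F$ and a cyclic extension. Each is a comparison of two gerbes bound by a torus $I$, and each has a global obstruction in the dual of $H^1(F,X^*(I))$. Such obstructions normally lead to endoscopy, or are removed by a Steinberg hypothesis as in \cite{Kot88} and \cite{Lab99}. Here $I$ is compact at infinity, so the obstruction group is killed by $2$. We arrange that the first obstruction is divisible by $2$, which is the origin of the square, and that the second has odd order.

Section \ref{sec:comp} reviews algebraic modular forms and abelian motives and makes the first comparison. Section \ref{sec:var} constructs the varieties and proves purity when the local degree is large. Section \ref{sec:bc} makes the second comparison and deduces the main theorem. The two refinements are in Section \ref{sec:sq}.

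\section{Notation}

A \emph{Weil $q$-number} of weight $w\in\Z$ is an algebraic number $\alpha$ such that $q^n\alpha$ is integral for some $n$ and all complex conjugates of $\alpha$ have absolute value $q^{w/2}$. Thus $\alpha$ is a Weil $q$-number if and only if $\alpha^a$ is a Weil $q^a$-number.

Throughout, $F$ is a totally real number field, $\A_f$ is its ring of finite adeles, and $G$ is a connected reductive $F$-group with $G(F\otimes\R)$ compact. We fix a place $\p\mid p$ at which $G$ is unramified, with ring of integers $O$, uniformizer $\varpi$ and residue field of order $q$, and put $d_\p=[F_\p:\Q_p]$. We fix a reductive $O$-model of $G$ with opposite Borel subgroups $B=TN$ and $B^-=TN^-$. Let $J\subset G(O)$ be the Iwahori subgroup attached to $B$, and $T_0=T(O)$. The lattice $X_*$ of $F_\p$-rational cocharacters of $T$ is identified with $T(F_\p)/T_0$ by $\lambda\mapsto\lambda(\varpi)$. We call $\lambda$ \emph{positive} if it pairs strictly positively with all roots in $N$. The letter $\lambda$ will denote a positive element of $X_*$, and $z=\lambda(\varpi)$.

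We fix a faithful $F$-representation $V$ of $G$ with an invariant totally positive definite symmetric form $\beta$. We write $V_\Q$ for $V$ regarded as a $\Q$-vector space. By \cite[Proposition 3.1]{Del82} there are finitely many tensors $s_i\in V^{\otimes_F r_i}$ whose common stabilizer in $\mathrm{GL}(V)$ is $G$. Let $r_0\geq2$ bound all $r_i$. The same $V$, $s_i$ and $r_0$ can be used over any totally real extension of $F$.

\section{Comparison of torsors and motives}\label{sec:comp}

In this section we write the trace of a Hecke operator at $\p$ as a sum over fixed points, and identify these fixed points with motives.

\subsection{Review of algebraic modular forms}\label{sub:amf}

Fix a $G$-torsor $c$ over $\A_f$ that is trivial at $\p$, and a compact open subgroup $K^\p=\prod_{v\neq\p}K_v$ of its automorphism group away from $\p$. Outside of Subsection \ref{sub:st} only the trivial torsor $c$ will be needed. We always assume that $K^\p$ is \emph{small}. By this we mean that for some odd prime $\ell_0\neq p$ the torsor $c$ is trivial above $\ell_0$, and $K^\p$ preserves a lattice in $V\otimes_\Q\Q_{\ell_0}$ and acts trivially on it modulo $\ell_0$. Put $K=K^\p J$ and $K_0=K^\p T_0$.

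Consider the pairs $(P,\eta K)$, where $P$ is a $G$-torsor over $F$ that is trivial at the real places and $\eta:c\to P_{\A_f}$ is an isomorphism. They have no non-trivial automorphisms and fall into finitely many isomorphism classes. Let $V_P$ be the twist of $V$ by $P$. For $j\geq0$ put
\[ \mc A=\mc A(c,K,j)=\bigoplus_{(P,\eta K)}(V_P\otimes_\Q\C)^{\otimes j}. \]
This is the sum, over the finitely many $P$ that occur, of the spaces of algebraic modular forms on $\Aut(P)$ of level $K$ and weight $V_\Q^{\otimes j}$. The representation $V_\Q\otimes\C$ of the compact group $G(F\otimes\R)$ is faithful and self-dual. Hence for any automorphic representation $\pi$ of $G$ the Hecke module $\pi_f^K$ occurs in $\mc A$, for trivial $c$ and a suitable $j$.

Let $U$ be the Hecke operator of the double coset $JzJ$. Then $U^n$ is the operator of $Jz^nJ$. If $\pi_\p$ embeds into the normalized induction from $B$ of an unramified character $\chi$, then
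\begin{equation}\label{eq:eigen}
\chi(z)\,\delta_B(z)^{-1/2}\ \text{ is an eigenvalue of $U$ on $\pi_\p^J$},
\end{equation}
see \cite[\S2]{Cas80}. The factor $\delta_B(z)^{-1/2}$ lies in $q^{\Z/2}$.

The following lemma is well known, compare \cite{Lab90}. We state it in the twisted form required in Section \ref{sec:bc}.

\begin{lem}\label{lem:contr}
Let $F'/F_\p$ be a finite unramified extension, $\theta$ an automorphism of it, and $J'$, $T_0'$ the analogues over $F'$ of $J$, $T_0$. Every element of $J'zJ'$ has the form $y^{-1}t\theta(y)$ with $y\in J'$ and $t\in zT_0'$. If $y\in J'$, and both $t$ and $y^{-1}t\theta(y)$ lie in $zT_0'$, then $y\in T_0'$.
\end{lem}
\begin{proof}
Let $O'$ be the ring of integers of $F'$. Give the set of $O'$-points of the flag variety the metric defined by congruences. Then $J'$ and $\theta$ act by isometries. The $J'$-orbits of $B^-$ and $B$ are $N(O')\cdot B^-$ and $N^-(\varpi O')\cdot B$. The first is strictly contracted by $z$ and the second by $z^{-1}$. So for $g\in J'zJ'$ the map $g\theta$ has exactly one fixed point in each orbit. We move the first to $B^-$ by an element of $J'$, and then the second to $B$ by an element of $N^-(\varpi O')$. After this twisted conjugation $g$ lies in $T(F')\cap J'zJ'=zT_0'$. In the second assertion, the uniqueness of the fixed points shows that $y$ fixes $B$ and $B^-$.
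\end{proof}

Let $\Fix(n)$ be the set of isomorphism classes of triples $(P,\gamma,\eta K_0)$, with $P$ and $\eta$ as above, $\gamma\in\Aut(P)$, and $\eta^{-1}\gamma\eta\in z^nK_0$. The diagonal terms of $U^n$ on $\mc A$ are indexed by the triples $(P,\gamma,\eta K)$ with $\eta^{-1}\gamma\eta\in Kz^nK$. By Lemma \ref{lem:contr} these correspond bijectively to the elements of $\Fix(n)$. So $\Fix(n)$ is finite and
\begin{equation}\label{eq:trace}
\tr(U^n|\mc A)=\sum_{\Fix(n)}\tr(\gamma|V_\Q)^j\qquad(n\geq1).
\end{equation}

A Galois-stable strongly regular semi-simple conjugacy class $\cl$ in $G(\ol F)$ determines an $F$-torus $I$, its abstract centralizer, together with an element $\gamma_\cl\in I(F)$. We call $\cl$ \emph{$n$-admissible} if $I(F\otimes\R)$ is compact, $\gamma_\cl$ lies in a compact subgroup of $I(F_v)$ for all finite $v\neq\p$, and $\cl$ becomes at $\p$ the class of an element $t\in z^nT_0$. As $\lambda$ is positive, the elements of $z^nT_0$ are strongly regular and no two of them are conjugate. So $t$ is unique and identifies $I_{F_\p}$ with $T$. The class of $\gamma$ is $n$-admissible for each element of $\Fix(n)$, and $\tr(\gamma|V_\Q)$ depends only on this class.

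\subsection{Review of abelian motives}

Let $k=\ol\F_p$. We fix a trivialization of $\hat\Z^p(1)$ over $k$ and put $\A^p=\hat\Z^p\otimes\Q$. Let $\mc W$ be the colimit of the groups of Weil $p^n$-numbers under the power maps. We write $[\alpha,p^n]$ for its elements and call them germs. The \emph{slope} of $[\alpha,p^n]$ at a $p$-adic place $w$ of $\ol\Q$ is $w(\alpha)/w(p^n)$. By Kronecker's theorem a germ is determined by its slopes.

Let $\mc M$ be the category of numerical motives generated by the abelian varieties over $k$.

\begin{thm}\label{thm:mot}\ 
\begin{enumerate}
\item $\mc M$ is a semi-simple Tannakian category over $\Q$. Grading by the eigenvalues of Frobenius makes $\mc M\otimes\ol\Q$ equivalent to the category of $\mc W$-graded vector spaces. The functor $h^1$ is an anti-equivalence from abelian varieties up to isogeny to the objects of weight $1$ with slopes in $[0,1]$.
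\item \'Etale and crystalline cohomology define exact tensor functors from $\mc M$ to free $\A^p$-modules and to isocrystals. The slopes of the isocrystal are those of the germs.
\item There is a notion of positive form on the pure objects of $\mc M$, stable under tensor products, duals and restriction to subobjects. The positive forms on $h^1(A)$ are those given by rational polarizations of $A$. Every finitely generated tensor subcategory of weight $0$ has a real fibre functor, unique up to isomorphism, under which a symmetric form is positive if and only if it becomes positive definite.
\item Let $A$ be an abelian variety over $\ol\Q$ with good reduction at a $p$-adic place. The \'etale and crystalline specializations of a Hodge class on $A$ are the classes of a single rational algebraic cycle on the reduction.
\end{enumerate}
\end{thm}

Milne showed that the Hodge conjecture for CM abelian varieties, now proved in \cite[Theorem 1.1]{OAI26a}, implies the Tate conjecture and the standard conjectures for abelian varieties over $k$ \cite{Mil99}, \cite{Mil02}. Parts 1--3 follow from these by \cite[\S2]{Mil94} and \cite[\S\S4,5]{DM82}. Part 4 is the algebraic specialization theorem of \cite{OAI26b}. There the crystalline specialization is defined through de Rham cohomology.

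We write $\omega$ for the pair of functors in part 2 and call it the realization. Let $\mc M_F$ be the $F$-linear Tannakian category of objects of $\mc M$ with an action of $F$. For each place $v$ of $F$, parts 2 and 3 give an $F_v$-linear realization $\omega_v$, defined in weight $0$ if $v$ is real. For $v\mid p$ it takes values in isocrystals with an action of $F_v$, and we identify those of slope $0$ with $F_v$-vector spaces. Fix an invertible isocrystal $\mc O(1)$ with $F_\p$-action of slope $1/d_\p$, and define a tensor functor $b_\lambda$ on $\Rep(T)$ by
\[ b_\lambda(W)=\bigoplus_iW_i\otimes\mc O(1)^{\otimes i}, \]
where the $W_i$ are the weight spaces of $\lambda$. We use the same name for the resulting functor on $\Rep(G)$. Its automorphism group is $T(F_\p)$, because $\lambda$ is regular.

\begin{dfn}
A \emph{$G$-motive of type $\lambda$} is an exact $F$-linear tensor functor $M$ from $\Rep(G)$ to the objects of weight $0$ in $\mc M_F$, such that $\omega_\p M\cong b_\lambda$, the functor $\omega_vM$ has slope $0$ at the other $v\mid p$, and the $G$-torsor $\omega_vM$ is trivial at the real places $v$.
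\end{dfn}

The last condition says that $\mathrm{Tr}_{F/\Q}\beta$ induces a positive form on $M(V)$. Indeed, a class in $H^1(\R,G)$ is represented by an $x\in G(\R)$ with $x^2=1$, and the twisted form is positive definite only when $x=1$.

At the finite places away from $\p$ the realization of $M$ is an adelic $G$-torsor. Let $\mc I$ be the set of isomorphism classes of pairs $(M,\eta)$, where $\eta$ identifies $c$ with this torsor and $b_\lambda$ with $\omega_\p M$. The group $\mathbf G=\Aut(c^\p)\times T(F_\p)$ contains $z$ and $K_0$ and acts on $\mc I$. Let $\Fix^\mot(n)$ be the set of isomorphism classes of triples $(M,\gamma,\eta K_0)$ with $\gamma\in\Aut(M)$ and $\eta^{-1}\gamma\eta\in z^nK_0$. Any two fibre functors are isomorphic over a common extension field. So $\gamma$ has a well-defined Galois-stable conjugacy class in $G(\ol F)$, and the functors $\omega_v$ show that it is $n$-admissible.

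\subsection{Gerbes bound by a torus that is compact at infinity}

Let $I$ be an $F$-torus with $I(F\otimes\R)$ compact, $\mc H$ a gerbe over $F$ bound by $I$, and $(h_v)$ a family of objects $h_v\in\mc H(F_v)$ indexed by all places. We call the family \emph{adelic} if there is $h\in\mc H(F)$ with $h\cong h_v$ for almost all $v$. This then holds for every $h\in\mc H(F)$. We call the family \emph{global} if there is $h$ with $h\cong h_v$ for all $v$. Products and powers of gerbes and of their objects are contracted products over $I$.

\begin{lem}\label{lem:gerbe}
If all $\mc H(F_v)$ are non-empty, then so is $\mc H(F)$. Let $(h_v)$ be an adelic family.
\begin{enumerate}
\item The family $(h_v^2)$ in $\mc H^2$ is global.
\item If an odd power of $(h_v)$ is global, then so is $(h_v)$.
\item If $I$ is anisotropic at a place $u$, then $(h_v)$ becomes global after changing $h_u$.
\end{enumerate}
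\end{lem}
\begin{proof}
Put $X=X^*(I)$ and let $\Gamma$ be the absolute Galois group of $F$. If $I$ is anisotropic at $v$, the restriction map $H^1(F,X)\to H^1(F_v,X)$ is the inclusion
\[ (X\otimes\Q/\Z)^\Gamma\subset(X\otimes\Q/\Z)^{\Gamma_v}. \]
This applies to a real place, where $\Gamma_v$ acts by $-1$. So $H^1(F,X)$ is killed by $2$ and has no non-zero locally trivial class. We now use Poitou--Tate duality for tori \cite[Theorem I.4.20]{Mil06}. It shows that $H^2(F,I)$ has no non-zero locally trivial class, which is the first assertion. It also gives the exact sequence
\[ H^1(F,I)\to\bigoplus_vH^1(F_v,I)\to H^1(F,X)^\vee. \]
For $h\in\mc H(F)$ the differences $h_v-h$ define an element of the middle group. Its image on the right is independent of $h$, is additive under products, and vanishes if and only if $(h_v)$ is global. This gives 1 and 2. In case 3 the map $H^1(F_u,I)\to H^1(F,X)^\vee$ is dual to the above inclusion, hence surjective.
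\end{proof}

\subsection{A bijection $\Fix(n)\to\Fix^\mot(n)$}

\begin{pro}\label{pro:comp}
If $\lambda\in2X_*$, there is for every $n\geq1$ a bijection $\Fix(n)\to\Fix^\mot(n)$ that preserves the conjugacy class of $\gamma$.
\end{pro}
\begin{proof}
Fix an $n$-admissible class $\cl$, with torus $I$ and element $t\in z^nT_0$. For $\xi\in X^*(I)$ the number $\xi(\gamma_\cl)$ is a Weil number of weight $0$. So we have a Galois-equivariant homomorphism
\[ \phi:X^*(I)\to\mc W,\qquad\xi\mapsto[\xi(\gamma_\cl),q^n]. \]
The slope of $\phi(\xi)$ at a $p$-adic place $w$ of $\ol F$ is $0$ if $w\nmid\p$. If $w\mid\p$ it is $\langle\xi,\lambda\rangle/d_\p$, where $w$ and $t$ are used to identify $X^*(I)$ with $X^*(T)$.

Let $\mc G$ be the gerbe of pairs $(P,\gamma)$ consisting of a $G$-torsor and an automorphism of class $\cl$. It is bound by $I$. Next consider a tensor functor $M:\Rep(G)\to\mc M\otimes F'$, for an extension $F'$ of $F$, with an automorphism $\gamma$ of class $\cl$. Over an algebraic closure, $M$ is a $\mc W$-grading of the forgetful functor that commutes with $\gamma$. Such a grading is a homomorphism $X^*(I)\to\mc W$. The pairs $(M,\gamma)$ for which this homomorphism is $\phi$ form a gerbe $\mc G^\mot$, also bound by $I$. Every pair of class $\cl$ that occurs in $\Fix^\mot(n)$ lies in $\mc G^\mot(F)$, since its homomorphism has the same slopes as $\phi$.

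Let $\mc H$ be the gerbe of tensor functors from $\Rep(I)$ to motives that put each $\xi$ in degree $\phi(\xi)$. For $v\neq\p$ the functor $\omega_v$ maps $\mc H_{F_v}$ to the gerbe of $I$-torsors. It induces the identity on the band and is therefore an equivalence. Let $h_v$ correspond to the trivial torsor. In the same way $\omega_\p$ is an equivalence onto the gerbe of $T$-isocrystals with the slopes of $b_\lambda$, and we let $h_\p$ correspond to $b_\lambda$. By Lemma \ref{lem:gerbe} the gerbe $\mc H$ has an object over $F$. Its realization is an adelic $I$-torsor and hence trivial at almost all places. So the family $(h_v)$ is adelic. Up to this point $\lambda$ could have been any positive element of $X_*$.

Since $\lambda/2\in X_*$, we can repeat the construction with $\xi\mapsto[\xi(\gamma_\cl),q^{2n}]$ and $b_{\lambda/2}$. This gives a gerbe and an adelic family whose squares are $\mc H$ and $(h_v)$. By Lemma \ref{lem:gerbe} there is thus an $h\in\mc H(F)$ with $\omega_\p h\cong b_\lambda$ and with $\omega_vh$ trivial for all $v\neq\p$. We fix such an isomorphism at $\p$ and an adelic trivialization away from $\p$.

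For $(P,\gamma)\in\mc G(F)$ the torus $I$ is the centralizer of $\gamma$ in $\Aut(P)$, so it acts on the twist $W_P$ of each $W\in\Rep(G)$. Put $M(W)=h(W_P)$. This defines a morphism $\mc G\to\mc G^\mot$ that is the identity on the band, hence an equivalence. Our trivializations identify the realization of $M$ away from $\p$ with the localization of $P$, compatibly with $\gamma$. The same holds at the real places. At $\p$ the isomorphisms from the trivial torsor with automorphism $t$ to $(P_{F_\p},\gamma)$ correspond $T(F_\p)$-equivariantly to the isomorphisms $(b_\lambda,t)\to(\omega_\p M,\gamma)$. So the equivalence matches the conditions at the real places and the level structures $\eta K_0$.
\end{proof}

\section{Motives with small slopes as points of a variety}\label{sec:var}

We now show that $\mc I/K_0$ is a constructible subset of a variety over a finite field, on which Frobenius acts by a power of $z$. From Subsection \ref{sub:amb} on we assume
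\begin{equation}\label{eq:small}
d_\p\geq(4r_0+2)\,|i|\quad\text{for every weight $i$ of $\lambda$ on $V$.}
\end{equation}

\subsection{Tensor products of abelian schemes}

For an abelian scheme $A$ over a $k$-variety we write $\omega(A)$ for the pair formed by the lisse $\A^p$-sheaf and the $F$-isocrystal of its first cohomology.

\begin{pro}\label{pro:tensor}
Let $m=2r+1$. Let $A_1,\dots,A_m$ be polarized abelian schemes over an integral $k$-variety $Z$, whose slopes at the generic point lie in $[r/m,(r+1)/m]$. There exist an integral affine variety $Z'$ dominating $Z$, a polarized abelian scheme $C$ over $Z'$, a non-zero definite quadratic space $\mathsf U$ over $\Q$, and an isomorphism over $Z'$
\[ \iota:\omega(C)\to\omega(A_1)\otimes\dots\otimes\omega(A_m)(r)\otimes\mathsf U \]
with the following properties. It respects the forms up to a non-zero rational factor, and its fibre at every $k$-point of $Z'$ is the realization of an isomorphism in $\mc M$.
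\end{pro}
\begin{proof}
We first construct lifts to characteristic $0$. Let $k'$ be an algebraic closure of $k(Z)$ and $W'$ its ring of Witt vectors. Choose an integer $f$ divisible by $m$ and by the denominators of all the slopes. Choose a CM field $\mathsf K$ of degree $2f$ in which $p$ is the product of two distinct conjugate primes $\mathfrak q$ and $\bar{\mathfrak q}$. Give $\mathsf K$ the form $\mathrm{Tr}(x\bar y)$ and give $A_a\otimes O_{\mathsf K}$ the product polarization. Divide $\{1,\dots,f\}$ into blocks $B_1,\dots,B_m$ of equal size, with indices read modulo $m$.

Fix $a$. The $\mathfrak q$-part of the isocrystal of $A_a\otimes O_{\mathsf K}$ over $k'$ is a sum $\bigoplus_{i\in\Z/f}H_i$ over the embeddings $\mathsf K_{\mathfrak q}\to W'[1/p]$, and the Frobenius $\varphi$ maps $H_{i-1}$ to $H_i$. By the Dieudonn\'e--Manin theorem $H_0$ has a basis $(e_l)$ with $\varphi^fe_l=p^{f\mu_l}e_l$, where the $\mu_l$ are the slopes of $A_a$. Our assumption allows us to choose sets $S_l$ with
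\[ |S_l|=f\mu_l,\qquad B_{a+1}\cup\dots\cup B_{a+r}\subset S_l\subset B_a\cup B_{a+1}\cup\dots\cup B_{a+r}. \]
Put $e_{l,i}=p^{-|S_l\cap[1,i]|}\varphi^ie_l$ for $0\leq i\leq f$. Then $e_{l,f}=e_{l,0}$, and $\varphi e_{l,i-1}$ equals $pe_{l,i}$ if $i\in S_l$ and $e_{l,i}$ otherwise. So these vectors span a Dieudonn\'e lattice. Together with its dual in the $\bar{\mathfrak q}$-part it defines an abelian variety over $k'$ with $O_{\mathsf K}$-action, isogenous to $A_a\otimes O_{\mathsf K}$. The given rational polarization is perfect on its $p$-divisible group.

The $\mathfrak q$-part of this $p$-divisible group lifts to $W'$ with its $O_{\mathsf K}$-action. This follows from Grothendieck--Messing theory, since $O_{\mathsf K}\otimes W'$ is a product of copies of $W'$ and the Hodge filtration can be lifted in each factor. We lift the $\bar{\mathfrak q}$-part by duality. The theorems of Serre--Tate and Grothendieck then give a polarized abelian scheme $\tilde A_a$ over $W'$ with $O_{\mathsf K}$-action.

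Identify an algebraic closure of $W'[1/p]$ with $\C$. In the component with index $i-1$ of $H^1(\tilde A_a)$, the Hodge filtration has rank $|\{l:i\in S_l\}|$. Suppose that $i\in B_b$. This component is then purely of type $(1,0)$ for the $r$ indices $a=b-1,\dots,b-r$, and purely of type $(0,1)$ for the $r$ remaining indices $a\neq b$. By Hodge symmetry the same description, with the two types exchanged, holds at the conjugate embeddings. It follows that
\[ H=H^1(\tilde A_1(\C),\Q)\otimes_{\mathsf K}\dots\otimes_{\mathsf K}H^1(\tilde A_m(\C),\Q)(r) \]
is a Hodge structure of type $\{(1,0),(0,1)\}$. It is the direct summand of the tensor product over $\Q$ cut out by an idempotent $\epsilon\in\mathsf K^{\otimes m}$. It inherits from that tensor product a lattice and a polarization. So there is a complex abelian variety $C$, polarized by a multiple of this form, with an isomorphism $\iota:H^1(C,\Q)\to H$ that matches the lattices.

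The class $\iota$ is absolute Hodge \cite[Theorem 2.11]{Del82}. For an automorphism $\sigma$ of $\C$ over $W'[1/p]$, the map $\sigma(\iota)^{-1}\iota$ is thus an isomorphism of integral Hodge structures, and comes from an isomorphism between $C$ and $\sigma C$. These isomorphisms form a descent datum. It is continuous because $C$ and $\iota$ are defined over a finite extension of $W'[1/p]$. Hence $C$, its polarization and $\iota$ descend to $W'[1/p]$. Through $\iota$ the $\ell$-adic cohomology of $C$ is unramified, so $C$ extends to an abelian scheme over $W'$.

It remains to spread out. Our abelian schemes, with their endomorphisms and polarizations, are defined over a finitely generated $\Z_{(p)}$-subalgebra $R_0$ of $W'$. Every finitely generated $\Q$-subalgebra of $W'[1/p]$ lies in $R_0[1/p]$ for a suitable $R_0$. So we may assume that over $R_0[1/p]$ the class $\iota$ extends to a section of \'etale cohomology and to a horizontal section of de Rham cohomology. These form an absolute Hodge class at every point \cite[\S2]{Del82}. By N\'eron desingularization \cite[\S4]{Ar69} the map $R_0\to W'$ factors through a smooth $\Z_{(p)}$-algebra $R$.

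The prime-to-$p$ \'etale component of $\iota$ extends over $R$ because $R$ is normal. The de Rham component is horizontal, so it defines an isomorphism of crystals up to isogeny on $R/p$, from $H^1(C)$ to the image of $\epsilon$. Every $k$-point of $R$ lifts to a point with values in the strict henselization of $\Z_{(p)}$, which consists of algebraic numbers. By Theorem \ref{thm:mot}(4) the fibres of $\iota$ at the $k$-point are the realizations of a morphism in $\mc M$. In particular the crystalline component commutes with Frobenius at all closed points, and hence everywhere.

Finally let $Z'$ be the spectrum of a finitely generated $k$-subalgebra of $k'$ that contains the image of $R$ and the coordinate ring of an affine open subset of $Z$, and over which the quasi-isogenies between $A_a\otimes O_{\mathsf K}$ and $\tilde A_a$ are defined. We pull everything back to $Z'$ and take $\mathsf U=\epsilon\,\mathsf K^{\otimes m}$.
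\end{proof}

\subsection{An ambient variety}\label{sub:amb}

Fix a supersingular elliptic curve $A_0$ over $k$. Put $L=h^1(A_0)$ and $D=\End(L)$. The motive $L\otimes L^\vee$ is a sum of four copies of the unit object $\mathbf 1$, and $\mathrm{Hom}(\mathbf 1,L\otimes L^\vee)=D$. For an abelian variety $A$ over $k$ put $\mathsf N(A)=h^1(A)\otimes L^\vee$. By a \emph{motivic tensor} of degree $r$ on $A$ we mean a morphism $\mathbf 1\to\mathsf N(A)^{\otimes r}$ in $\mc M$. By Theorem \ref{thm:mot}(3), a polarization of $A$ gives a positive definite rational form $\langle\ ,\ \rangle$ on these.

Let $V_0$ be the value of $(c^\p,b_\lambda)$ on $V$. It consists of an $\A^p$-module and an isocrystal. Put $H_0=V_0\otimes\omega(L)$, and let $\psi_0$ be the product of $\mathrm{Tr}_{F/\Q}\beta$ with the form of $A_0$. By \eqref{eq:small} the slopes of $H_0$ differ from $1/2$ by at most $1/(4r_0+2)$. Put $\mathsf N_0=H_0\otimes\omega(L)^\vee$; it contains $V_0$ as a direct summand. Let $\tau$ be the following finite family of tensors on $\mathsf N_0$, of degrees at most $r_0$. It contains the endomorphisms given by a basis of $F\otimes_\Q D$ acting on $H_0$, viewed as tensors of degree $2$ by means of the form. It also contains the $s_i$, viewed through $V_0^{\otimes_Fr_i}\subset V_0^{\otimes r_i}\subset\mathsf N_0^{\otimes r_i}$. The stabilizer of $(\psi_0,\tau)$ in $\Aut(H_0)$ is $\mathbf G$.

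Consider triples $(A,\psi,\eta)$ consisting of an abelian variety over $k$ up to isogeny, a rational polarization, and an isomorphism $\eta:H_0\to\omega(A)$. Call a triple \emph{special} if $\eta$ carries $\psi_0$ to $\psi$ and $\tau$ to a family of motivic tensors.

\begin{lem}\label{lem:special}
Setting $h^1(A)=M(V)\otimes L$ defines a $\mathbf G$-equivariant bijection from $\mc I$ to the set of isomorphism classes of special triples.
\end{lem}
\begin{proof}
The map is well defined by parts 1 and 3 of Theorem \ref{thm:mot}. Conversely, let a special triple be given. We have $\End(\mathsf N(A))=\End(h^1(A))\otimes\End(L^\vee)$. So the first part of $\tau$ comes from an action of $F\otimes D$ on $h^1(A)$, for which $\eta$ is linear. The subobject $M_V=\underline{\mathrm{Hom}}_D(L,h^1(A))$ of $\mathsf N(A)$ lies in $\mc M_F$, and $M_V\otimes L\to h^1(A)$ is an isomorphism, as one sees in a realization. The second part of $\tau$ gives tensors on $M_V$ which, under a fibre functor over an algebraically closed field, make it isomorphic to $(V,(s_i))$. Since $G$ is the stabilizer of the $s_i$, Tannakian duality shows that $M_V$ with these tensors is $M(V)$ for a tensor functor $M$, unique up to unique isomorphism. The form on $M(V)$ is positive, being a positive multiple of the restriction of the form on $\mathsf N(A)$. Finally $\eta$ comes from an isomorphism $V_0\to\omega(M(V))$ that preserves the tensors.
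\end{proof}

Choose a $K_0$-stable lattice $\Lambda\subset H_0$, consisting of a $\hat\Z^p$-lattice and a Dieudonn\'e lattice, on which $K_0$ acts trivially modulo $\ell_0$. For any triple, $\eta(\Lambda)$ singles out an abelian variety in the isogeny class $A$. We scale $\Lambda$ so that for special triples $\psi$ is an integral polarization of this variety. Its degree $\Delta$ depends only on $\Lambda$. For a multiple $\mathfrak n$ of $\ell_0$ let $K(\mathfrak n)\subset\Aut(\Lambda)$ be the subgroup acting trivially on $\Lambda/\mathfrak n\Lambda$, and put $K'=K_0K(\mathfrak n)$.

Let $Y(k)$ be the set of isomorphism classes of $(A,\psi,\eta K')$, where $(A,\psi)$ is an abelian variety with a polarization of degree $\Delta$, and $\eta$ is any isomorphism from $\Lambda$ to its integral first cohomology. These objects have no non-trivial automorphisms. The set $Y(k)$ consists of the $k$-points of a variety $Y$. Indeed, let $\mathbb X$ be the $p$-divisible group of $\Lambda$. In the moduli scheme with level $\ell_0$, the locus where the $p$-divisible group is geometrically isomorphic to $\mathbb X$ is locally closed \cite[Theorem 2.2]{Oor04}. On the perfection of this locus the isomorphisms with $\mathbb X$ form a pro-finite \'etale torsor under $\Aut(\mathbb X)$ \cite[\S2.2]{CS24}. We thus obtain $Y$ as a finite \'etale cover of the locus. We also obtain a $K'$-torsor $\tilde Y$ over the perfection of $Y$, on which there is a universal $\eta$.

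\begin{lem}\label{lem:inj}
If $\mathfrak n$ is sufficiently divisible, the map $\mc I/K_0\to Y(k)$ is injective.
\end{lem}
\begin{proof}
Two elements with the same image are represented by special triples $(A,\psi,\eta)$ and $(A,\psi,\eta g)$ with $g\in K(\mathfrak n)$. For each member $\tau_i$ of $\tau$ the tensor $x=\eta g\tau_i-\eta\tau_i$ is motivic. Positivity gives $0\leq\langle x,x\rangle\leq4\langle\tau_i,\tau_i\rangle$. The realizations show that $\langle x,x\rangle/\mathfrak n^2$ has a denominator bounded in terms of $\Lambda$ and $\tau$ alone. So $x=0$ for large $\mathfrak n$. Then $g$ lies in $\mathbf G\cap K(\mathfrak n)$, which is contained in $K_0$ for sufficiently divisible $\mathfrak n$.
\end{proof}

We fix such an $\mathfrak n$ and let $\mc X\subset Y(k)$ be the image of $\mc I/K_0$.

\subsection{Constructibility}

\begin{pro}\label{pro:constr}
The subset $\mc X$ of $Y(k)$ is constructible.
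\end{pro}
\begin{proof}
By Lemma \ref{lem:special}, a point $(A,\psi,\eta K')$ lies in $\mc X$ if and only if there is a family $x=(x_i)$ of motivic tensors on $A$ with
\begin{equation}\label{eq:cond}
\eta^{-1}(\psi,x)\in K'\cdot(\psi_0,\tau).
\end{equation}
Let $Z\subset Y$ be an integral closed subvariety. By Chevalley's theorem and noetherian induction it is enough to find a dominant $Z'\to Z$ such that the preimage of $\mc X$ in $Z'(k)$ is constructible.

For each $r\leq r_0$ we apply Proposition \ref{pro:tensor} to $r$ copies of the universal abelian scheme $A$ and $r+1$ copies of $A_0$. The condition on the slopes holds by \eqref{eq:small}. As $L^\vee=L(1)$, we obtain over a common $Z'$ polarized abelian schemes $C_r$ and isomorphisms
\[ \iota_r:\omega(C_r)\to\omega(\mathsf N(A))^{\otimes r}\otimes\omega(L)\otimes\mathsf U_r. \]
Fix non-zero vectors $\mathsf e_r\in\mathsf U_r$. At a $k$-point of $Z'$, a tensor $x_i$ of degree $r$ in the realization of $\mathsf N(A)$ defines the map
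\begin{equation}\label{eq:hom}
\omega(L)\to\omega(C_r),\qquad l\mapsto\iota_r^{-1}(x_i\otimes l\otimes\mathsf e_r).
\end{equation}
Since the fibre of $\iota_r$ comes from $\mc M$, the tensor $x_i$ is motivic if and only if this map is induced by a quasi-homomorphism $g_i:C_r\to A_0$.

Suppose that \eqref{eq:cond} holds. The set $K'\tau$ is compact, and $\iota_r$ changes the integral structures by an amount that is bounded on $Z'$. So there is an integer $n_0$, independent of the point and of $x$, such that the $n_0g_i$ are homomorphisms. The norm of $g_i$ with respect to the polarizations is a fixed multiple of $\langle x_i,x_i\rangle=\langle\tau_i,\tau_i\rangle$. Hence $(n_0g_i)$ is a point of the scheme $S\to Z'$ of families of homomorphisms with these prescribed norms. This scheme is of finite type, because the norm bounds the degree of the graph.

Consider the following property of a $k$-point of $S$: its homomorphisms are $n_0$ times the maps \eqref{eq:hom}, for a family $x$ satisfying \eqref{eq:cond}. We claim that it holds on all or none of a given connected component $S^0$. Pull $\tilde Y$ back to the perfection of $S^0$ and take a connected component $\tilde S$ of the result. It surjects onto $S^0$. Over $\tilde S$ the isomorphisms $\eta$ and $\iota_r$ make $\omega(A)$ and $\omega(C_r)$ constant. Over a connected perfect $k$-scheme, every morphism between constant lisse sheaves or constant $F$-isocrystals is constant. So the realizations of $\psi$ and of the universal homomorphisms are constant on $\tilde S$, which proves the claim.

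The preimage of $\mc X$ in $Z'(k)$ is therefore the image of a union of connected components of $S$, and is constructible.
\end{proof}

\subsection{Counting points}

\begin{pro}\label{pro:count}
Assume \eqref{eq:small}. There is an integer $a\geq1$ such that for each $j$ the function
\[ n\mapsto\sum_{\Fix^\mot(an)}\tr(\gamma|V_\Q)^j\qquad(n\geq1) \]
is a finite linear combination of $n$-th powers of Weil $q^a$-numbers.
\end{pro}
\begin{proof}
Let $a$ be sufficiently divisible and $q'=q^a$. Let $\nu$ be the slope grading of the isocrystal $H_0$. Then $\mathbb X$ has a model over $\F_{q'}$ whose Frobenius endomorphism acts on the Dieudonn\'e module by $q'^{\,\nu}$. This element is central in the automorphism group of the isocrystal, so all automorphisms of $\mathbb X$ are defined over $\F_{q'}$. Thus $Y$ and its universal abelian scheme descend to $\F_{q'}$. We may assume that $a$ is even, that the scalar $q'^{\,1/2}$ belongs to the prime-to-$p$ part of $K'$, and that $a$ is divisible by the ramification index $e$ of $F_\p/\Q_p$.

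The Frobenius map of $Y$ sends $(A,\psi,\eta K')$ to its twist $(A',\psi',\eta'K')$ by the $q'$-power map. Let $\mathrm{Fr}:A\to A'$ be the relative Frobenius. Then $\mathrm{Fr}^*\eta'$ equals $\eta$ away from $p$ and $\eta q'^{\,\nu}$ at $p$. The quasi-isogeny $q'^{\,-1/2}\mathrm{Fr}$ preserves the polarizations. So, in terms of abelian varieties up to isogeny, the Frobenius map of $Y$ is right translation of $\eta$ by the element $q'^{\,\nu-1/2}$ at $p$. This element is trivial at the places $v\neq\p$. At $\p$ it acts on the part of $\lambda$-weight $i$ by $q'^{\,i/d_\p}=p^{ai/e}$. Hence
\[ q'^{\,\nu-1/2}=\lambda(p^{a/e})\in z^aT_0. \]
It follows that $\mc X$ is stable under Frobenius, which acts on $\mc X=\mc I/K_0$ as $z^a$. By Proposition \ref{pro:constr}, $\mc X$ is a finite disjoint union of locally closed subvarieties of $Y$ defined over $\F_{q'}$. The pairs $(M,\eta K_0)$ have no non-trivial automorphisms, so
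\[ \mc X(\F_{q'^{\,n}})=\Fix^\mot(an). \]

At a point $(M,\gamma,\eta K_0)$ of this set, the Frobenius endomorphism of $A$ over $\F_{q'^{\,n}}$ acts on $h^1(A)=M(V)\otimes L$ as $q'^{\,n/2}(\gamma\otimes1)$. Indeed, the quotient of the two is an automorphism of $(A,\psi,\eta K')$. The trace of this endomorphism is $2q'^{\,n/2}\tr(\gamma|V_\Q)$. So our sum is $(2q'^{\,n/2})^{-j}$ times the sum over $\mc X(\F_{q'^{\,n}})$ of the traces of Frobenius on the sheaf $H^1(A,\Q_\ell)^{\otimes j}$. On each piece of $\mc X$, the cohomology with compact support of this sheaf is a direct summand of that of the $j$-th fibre power of $A$. The proposition follows from the Grothendieck--Lefschetz formula and Deligne's theorem \cite[\S3.3]{Del80}.
\end{proof}

\begin{cor}\label{cor:large}
If $\lambda\in2X_*$ and \eqref{eq:small} holds, then every non-zero eigenvalue of $U$ on $\mc A$ is a Weil $q$-number.
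\end{cor}
\begin{proof}
By \eqref{eq:trace} and Proposition \ref{pro:comp}, the function in Proposition \ref{pro:count} is $\tr(U^{an}|\mc A)$. For an eigenvalue $\alpha\neq0$ of $U$, the sequence $(\alpha^a)^n$ occurs in it with a positive coefficient. Distinct geometric sequences are linearly independent, so $\alpha^a$ is a Weil $q^a$-number.
\end{proof}

\section{Reducing to the case of large local degree}\label{sec:bc}

To remove the condition \eqref{eq:small} we compare $\mc A$ with a space of forms over a cyclic extension of $F$. The local comparisons are those of Shintani and Kottwitz \cite{Kot86} and of Labesse \cite{Lab90}. We present them as twisting by objects of one gerbe, so that Lemma \ref{lem:gerbe} can assemble them. In this section $c$ is trivial.

\subsection{The twisted trace}

Let $d\neq p$ be an odd prime. Let $\Sigma$ be a finite set of finite places that contains $\p$ and the places above $d\ell_0$, and outside of which $K_v=G(O_v)$ for a reductive model of $G$. By the Grunwald--Wang theorem there is a cyclic extension $E/F$ of degree $d$ in which $\p$ is inert and the other places of $\Sigma$ split. It is totally real because $d$ is odd. Let $\theta$ generate its Galois group.

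At the places $v$ that ramify in $E$ we replace $K_v$ by the kernel of reduction to the residue field. We define $K_E=\prod_vK_{E,v}$ as follows. At a split place $K_{E,v}=K_v^d$. At an inert place $v\neq\p$ it is $G(O_{E_v})$. At a ramified place it is the kernel of reduction in $G(O_{E_v})$. At $\p$ it is the Iwahori subgroup. Let $\mc A_E$ be the space $\mc A(1,K_E,jd)$ for the group $G_E$, and $U_E$ the operator on it defined by $z$.

Choose one extension to $E$ of each embedding of $F$ into $\C$. For a $G$-torsor $P$ over $E$, the translates of this choice by the powers of $\theta$ give a decomposition $V_P\otimes_\Q\C=\bigoplus_{i\in\Z/d}V_P^{(i)}$. The summands
\[ W_P=\bigotimes_{i\in\Z/d}(V_P^{(i)})^{\otimes j}\subset(V_P\otimes_\Q\C)^{\otimes jd} \]
define a Hecke-stable subspace $\mc A_E'\subset\mc A_E$. The semi-linear bijection $V_P\to V_{\theta^*P}$ permutes the $V^{(i)}$ cyclically and so gives an isomorphism $W_P\to W_{\theta^*P}$. Thus $\theta^*$ defines an operator $\Theta$ on $\mc A'_E$, and $\Theta$ commutes with $U_E$.

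An isomorphism $\delta:\theta^*P\to P$ has a norm $\Nm\delta\in\Aut(P)$, its $d$-fold iterate, whose conjugacy class is defined over $F$. Let $\Fix^\theta(n)$ be the set of isomorphism classes of triples $(P,\delta,\eta K_E)$, with $(P,\eta K_E)$ as in Subsection \ref{sub:amf} and $\eta^{-1}\delta\,\theta^*\eta\in K_Ez^nK_E$. By Lemma \ref{lem:contr} the class $\cl$ of $\Nm\delta$ is $dn$-admissible. These triples index the diagonal terms of $\Theta U_E^n$. Since $\delta$ permutes the tensor factors of $W_P$ cyclically, its trace on $W_P$ is the trace of $\Nm\delta$ on one factor. Therefore
\begin{equation}\label{eq:twtrace}
\tr(\Theta U_E^n|\mc A'_E)=\sum_{\Fix^\theta(n)}\tr(\gamma_\cl|V_\Q)^j.
\end{equation}

\subsection{Comparison}

\begin{pro}\label{pro:bc}
For all $n\geq1$ we have $\tr(U^{dn}|\mc A)=\tr(\Theta U_E^n|\mc A'_E)$.
\end{pro}
\begin{proof}
Fix a $dn$-admissible class $\cl$, with torus $I$, and write $\gamma=\gamma_\cl$. By \eqref{eq:trace} and \eqref{eq:twtrace} it is enough to find a bijection between the parts of $\Fix(dn)$ and $\Fix^\theta(n)$ of class $\cl$. We may assume that $\gamma$ is topologically unipotent at the places that ramify in $E$, for otherwise both parts are empty.

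For $x\in I(F)$ let $\mc H_x$ be the gerbe whose objects over an extension $F'$ of $F$ are the pairs $(Q,\delta)$, with $Q$ an $I$-torsor over $E\otimes_FF'$ and $\delta:\theta^*Q\to Q$ of norm $x$. It is bound by $I$. We have $\mc H_x\mc H_y=\mc H_{xy}$, and by descent $\mc H_1$ is the gerbe of $I$-torsors. The gerbe $\mc H_\gamma^d=\mc H_{\gamma^d}$ has the object $(I,\gamma)$ over $F$.

An object $h=(Q,\delta)$ of $\mc H_\gamma$ defines a twisting functor
\[ (P,\gamma)\mapsto(Q\times^IP_E,\ \delta) \]
from $G$-torsors with an automorphism of class $\cl$ to pairs over $E$ with norm of class $\cl$. It is a morphism of gerbes bound by $I$, hence an equivalence. We will define objects $h_v\in\mc H_\gamma(F_v)$ with two properties:
\begin{itemize}
\item[(a)] Twisting by $h_v$ matches bijectively the level structures at $v$ allowed in $\Fix(dn)$ and in $\Fix^\theta(n)$. At a real place it matches the trivial torsors.
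\item[(b)] The difference of $h_v^d$ and $(I,\gamma)$ in $H^1(F_v,I)$ is killed by a power of $d$.
\end{itemize}

\emph{Split places}, including the real ones. Take $h_v=(I,(\gamma,1,\dots,1))$. A $d$-tuple of $K_v$-level structures is stable under $\delta$ if and only if its members are equal and stable under $\gamma$. Moreover $h_v^d\cong(I,\gamma)$.

\emph{Ramified places.} Here $K_{E,v}$ is a pro-$\ell$ group for a prime $\ell\neq d$, and $K_v$ is its group of $\theta$-fixed points. The element $\gamma$ has a unique $d$-th root in the closure of $\langle\gamma\rangle$. Take $h_v=(I,\gamma^{1/d})$, so that $h_v^d=(I,\gamma)$. A $K_{E,v}$-orbit in $P(E_v)$ that is stable under $\delta=\gamma^{1/d}\theta$ is stable under $\gamma$, hence under $\gamma^{1/d}$ and $\theta$. As $H^1(\langle\theta\rangle,K_{E,v})$ is trivial, it meets $P(F_v)$ in exactly one $K_v$-orbit. This gives (a).

\emph{Inert places $v\neq\p$.} By Lang's theorem a level structure is the same as a model of the torsor over the ring of integers. Since $v\nmid d$, we can write $\gamma=\gamma'\gamma''$ in the closure of $\langle\gamma\rangle$, where $\gamma'$ has finite order $d^b$ and $\gamma''$ topologically generates a group of order prime to $d$. Let $E'/F_v$ be the unramified extension of degree $d^{b+1}$, and $\sigma$ a generator of its Galois group lifting $\theta$. Then $\mathrm{Spec}\,O_{E'}$ is a torsor over $O_{E_v}$ under $\langle\sigma^d\rangle$. On it $\sigma$ defines an isomorphism $\delta'$ whose norm generates this group. We identify that norm with $\gamma'$, and let $h_v$ be the induced $I$-torsor with $\delta=\delta'\cdot(\gamma'')^{1/d}$.

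Twisting by $h_v$ involves only \'etale covers of $O_v$ and the action of the closure of $\langle\gamma\rangle$. So it takes $\gamma$-stable models to $\delta$-stable models. Twisting by $h_v^{-1}$, followed by \'etale descent, is an inverse. This gives (a). The difference in (b) comes from $H^1(F_v,\langle\gamma'\rangle)$, so it is killed by $d^b$.

\emph{The place $\p$.} Here $I=T$ and $\gamma=z^{dn}t_0$ with $t_0\in T_0$. The $\langle\theta\rangle$-module $T_0'=T(O_{E_\p})$ is cohomologically trivial, again by Lang's theorem. Choose $\delta_0\in T_0'$ of norm $t_0$ and take $h_\p=(T,z^n\delta_0)$. The element $\delta_0^dt_0^{-1}$ has norm $1$, so $h_\p^d\cong(T,\gamma)$. On the untwisted side, the level structures are the $T_0$-orbits of trivializations in which the automorphism becomes $z^{dn}t_0$. On the twisted side, Lemma \ref{lem:contr} and the cohomological triviality of $T_0'$ identify them with the $T_0$-orbits of trivializations in which $\delta$ becomes $z^n\delta_0$. This gives (a).

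By Lemma \ref{lem:gerbe} the gerbe $\mc H_\gamma$ has an object $h$ over $F$. For almost all $v$ both $h$ and $h_v$ extend to $O_v$, and are then isomorphic over $O_v$. So the family $(h_v)$ is adelic. By (b) it has a global power whose exponent is a power of $d$. As $d$ is odd, Lemma \ref{lem:gerbe} shows that $(h_v)$ is global. We can therefore choose $h$ with isomorphisms $h\cong h_v$ for all $v$, integral for almost all $v$. By (a), twisting by $h$ gives the required bijection.
\end{proof}

\subsection{Purity}

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group over a totally real field $F$ such that $G(F\otimes\R)$ is compact, and let $\pi$ be an automorphic representation of $G$. Let $\p$ be a finite place at which $G$ is unramified, and suppose that $\pi_\p$ embeds into the normalized principal series of an unramified character $\chi$ of $T(F_\p)$. Then $\chi(t)^2$ is a Weil $q$-number for every $t\in T(F_\p)$.
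\end{thm}
\begin{proof}
Choose $K$ and $j$ so that $\pi_f^K\neq0$ occurs in $\mc A$. This remains true when $K^\p$ is shrunk. Let $\lambda\in2X_*$ be positive and let $\alpha$ be the eigenvalue \eqref{eq:eigen} of $U$. Choose an odd prime $d\neq p$ so large that \eqref{eq:small} holds with $d\cdot d_\p$ in place of $d_\p$, and let $E$ be as above.

The sequence $(\alpha^d)^n$ occurs with a positive coefficient in $\tr(U^{dn}|\mc A)$. Since $\Theta$ commutes with $U_E$, the trace of $\Theta U_E^n$ is a linear combination of $n$-th powers of eigenvalues of $U_E$. By Proposition \ref{pro:bc}, $\alpha^d$ is an eigenvalue of $U_E$ on $\mc A_E$. By Corollary \ref{cor:large}, applied over $E$, it is a Weil $q^d$-number. So $\alpha$, and with it $\chi(\lambda(\varpi))$, is a Weil $q$-number. The Weil $q$-numbers form a group, and the positive elements of $2X_*$ generate $2X_*$.
\end{proof}

\section{Removing the square}\label{sec:sq}

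We keep the notation of Theorem \ref{thm:main}. The condition $\lambda\in2X_*$ was used only to kill the obstruction in Proposition \ref{pro:comp}. We give two ways of recovering what was lost there.

\subsection{Places of odd residue degree}

\begin{thm}\label{thm:odd}
Suppose that $\pi_\p$ has a non-zero $G(O)$-fixed vector, that $q$ is not a square, and that $\chi^2$ has trivial stabilizer in the relative Weyl group. Then every $\chi(t)$ is a Weil $q$-number.
\end{thm}
\begin{proof}
Let $\Q^{\mathrm{cm}}$ be the compositum of all CM fields. It contains all totally real fields and all Weil numbers. The space $\mc A$ has an evident $\Q$-structure with a positive definite form. On its $G(O)$-fixed part, the rational spherical Hecke algebra at $\p$ is commutative and stable under adjoints. So its eigenvalues lie in $\Q^{\mathrm{cm}}$, as in \cite{Gro99}. The Satake isomorphism is defined over $\Q(\sqrt q)$. Hence every automorphism $\sigma$ of $\ol\Q$ over $\Q^{\mathrm{cm}}$ sends $\chi$ to a Weyl conjugate of $\chi$. By Theorem \ref{thm:main} it fixes $\chi^2$, and so by our assumption it fixes $\chi$.

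Thus $\alpha=\chi(t)$ lies in $\Q^{\mathrm{cm}}$, and $\alpha\bar\alpha$ is totally positive. If $w$ is the weight of $\alpha^2$, then $\alpha\bar\alpha=q^{w/2}$. As $q$ is not a square, $w$ must be even.
\end{proof}

\subsection{Representations with a Steinberg component}\label{sub:st}

\begin{thm}\label{thm:st}
Suppose that $G$ is adjoint and absolutely simple, and that $\pi_u$ is the Steinberg representation for some finite place $u\neq\p$. Then every $\chi(t)$ is a Weil $q$-number.
\end{thm}

We use the Euler--Poincar\'e functions of \cite[\S2]{Kot88}. For a class $c\in H^1(F_u,G)$ let $G_c$ be the corresponding inner form. Its Euler--Poincar\'e function can be written as a finite sum
\[ f_c=\sum_{K_u}n_{c,K_u}\,\mathrm{vol}(K_u)^{-1}1_{K_u},\qquad n_{c,K_u}\in\Z, \]
where $K_u$ runs over stabilizers of facets of the building and the kernels of their orientation characters. The orbital integral of $f_c$ at a strongly regular element vanishes if the centralizer is not compact. It equals $1$ if the centralizer is compact and is given volume $1$. The trace of $f_c$ on an irreducible unitary representation vanishes unless the representation is trivial or Steinberg. On the Steinberg representation it is $(-1)^{\mathrm{rk}\,G_c}$, where $\mathrm{rk}$ is the $F_u$-rank.

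\begin{proof}
Let $\lambda\in X_*$ be positive. As in the proof of Theorem \ref{thm:main}, it is enough to show that the eigenvalue $\alpha$ of \eqref{eq:eigen} is a Weil $q$-number. We choose $\ell_0$ prime to $u$, fix $j$ and the level $K^u$ away from $u$ so that $\pi$ occurs, and extend each $c$ by the trivial torsor away from $u$.

Let $\pi'$ be an automorphic representation of one of the groups $\Aut(P)$, with $\pi'_u$ trivial but not Steinberg. Then this group is isotropic at $u$, and $\pi'$ is one-dimensional by strong approximation. So $U$ acts on it by a root of unity times a power of $q$. Such $\pi'$ contribute only Weil $q$-numbers to the traces below.

Assume first that \eqref{eq:small} holds. We claim that
\begin{equation}\label{eq:ep}
\sum_{c,K_u}n_{c,K_u}\tr\big(U^n|\mc A(c,K^uK_u,j)\big)=\sum_{c,K_u}n_{c,K_u}\sum_{\Fix^\mot(n)}\tr(\gamma|V_\Q)^j,
\end{equation}
where $\Fix^\mot(n)$ is formed with $c$ and $K_u$. Expand the left side by \eqref{eq:trace}. On both sides, group the triples according to what remains when the level structure at $u$ is forgotten. Let $\cl$ be the class of such an object and $I$ its torus. The automorphism group of the object is a cocompact lattice $\Xi$ in $I(F_u)$, which acts freely on the level structures at $u$. So the object is counted with the weight $\mathrm{vol}(\Xi\backslash I(F_u))$ times the orbital integral of $f_c$ at $\gamma$. This weight is $0$ if $I$ is isotropic at $u$. Otherwise $\Xi$ is trivial and the weight is $1$.

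If $I$ is anisotropic at $u$, we apply part 3 of Lemma \ref{lem:gerbe} to the family $(h_v)$ in the proof of Proposition \ref{pro:comp}. We obtain an $h\in\mc H(F)$ that is isomorphic to $h_v$ for all $v\neq u$. The equivalence $\mc G\to\mc G^\mot$ that it defines matches the objects without level structure at $u$. This proves \eqref{eq:ep}.

The groups $\Aut(P)$ that occur in \eqref{eq:ep} are isomorphic to $G$ at all places other than $u$. By the product formula for the Kottwitz signs \cite{Kot83} their $F_u$-ranks have the same parity. So all representations that are Steinberg at $u$ contribute to the left side with the same sign. If $\alpha$ were not a Weil $q$-number, its contribution could not cancel, even when $n$ is restricted to the multiples of a fixed integer. This contradicts Proposition \ref{pro:count}.

In general we choose $d$ and $E$ as in the proof of Theorem \ref{thm:main}, with $u\in\Sigma$. We take $c=1$ and sum the identity of Proposition \ref{pro:bc} over $K_u$ with the coefficients $n_{1,K_u}$. Suppose that $\alpha$ is not a Weil $q$-number. By the same argument with signs, $(\alpha^d)^n$ occurs on the left with a non-zero coefficient.

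To evaluate the right side, let the level above $u$ vary. The spaces $\mc A'_E$ then form an admissible unitary representation of $G(F_u)^d$. The operator $\Theta$ permutes its isotypic components, and fixes only those of the form $\rho^{\boxtimes d}\otimes W_\rho$. On such a component it is the cyclic permutation of the factors, tensored with an operator $\Theta_\rho$ on $W_\rho$. The trace of the cyclic permutation on $(\rho^{K_u})^{\otimes d}$ is $\dim\rho^{K_u}$. So the right side is
\[ \sum_\rho\tr\rho(f_1)\,\tr(\Theta_\rho U_E^n|W_\rho). \]
Hence $\alpha^d$ is an eigenvalue of $U_E$ on an automorphic representation over $E$ that is trivial or Steinberg at the places above $u$. By the case already treated it is a Weil $q^d$-number. This contradicts our assumption on $\alpha$.
\end{proof}

\end{document}
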